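# The largest eigenvalue of critical random band matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find the limit law of the largest eigenvalue of an $N\times N$ complex Gaussian band matrix, with open boundary conditions, whose band width is of the critical order $N^{5/6}$. The law is an explicit Fredholm determinant built from two spectra of the cubic oscillator $-\partial_y^2+y^3/3-ty$, one on the real axis and one on the imaginary axis. It depends on the variance profile only through its second moment. To obtain it, we solve exactly a block tridiagonal model whose Schur complements follow a recursion on positive definite matrices driven by Wishart noise.

## 1. Introduction

Random band matrices interpolate between Wigner matrices and random Schrödinger operators, and are a basic testing ground for the localisation transition [Bou18]. For an $N\times N$ matrix of band width $W$, the transition at the spectral edge occurs at $W\asymp N^{5/6}$. Sodin [Sod10] proved, for periodic band matrices, that the largest eigenvalue has Tracy–Widom fluctuations when $W\gg N^{5/6}$, and that a different behaviour sets in, on the scale $W^{-4/5}$, when $W\ll N^{5/6}$. He left the critical regime as an open problem [Sod10, §9].

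The strongest results in that regime are due to Liu and Zou [LZ24, LZ26]. They proved that the critical correlation functions on a torus converge, and expressed integral transforms of the limits as infinite sums over diagrams. To our knowledge, no closed formula for the critical distribution function of the largest eigenvalue has been available for any band matrix. The purpose of this article is to give one.

To explain our approach, consider first Dyson's disordered chain [Dys53]. This is the $L\times L$ Hermitian tridiagonal matrix with zero diagonal and independent standard complex Gaussian entries $A_n$ above it. By Gaussian elimination, its spectrum lies below $\sqrt z$ if and only if the sequence
$$X_1=0,\qquad X_{n+1}=\frac{|A_n|^2}{z(1-X_n)}$$
stays below $1$ up to time $L$. This is a positive recursion with multiplicative gamma noise.

Arista, Bisi and O'Connell [ABO23] showed that another recursion of this kind, that of the log-gamma polymer, remains solvable on positive definite matrices. They replace gamma variables by Wishart matrices and products by $T_y(x)=y^{1/2}xy^{1/2}$. They then find a projection that evolves autonomously by an explicit Doob transform, and reach a singular initial state by a limit. We follow the same plan for Dyson's chain. When the $A_n$ are $d\times d$ Gaussian matrices, the recursion becomes, up to unitary conjugation,
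$$X_{n+1}=T_{(z(I-X_n))^{-1}}(A_nA_n^*),$$
and the underlying matrix is a band matrix of width of order $d$. We call it the *Ginibre chain*.

Our first result (Theorem 2.4) is an exact formula for the law of the largest eigenvalue of the Ginibre chain at finite $d$ and $L$. It involves two spectra of a confluent Heun operator.

Our main result (Theorems 3.8 and 4.1) is the critical limit, both for the Ginibre chain and for band matrices with a general variance profile. If the profile has second moment $\sigma^2$ and $N/(\sigma W)^{6/5}\to\ell\in(0,\infty)$, then
$$\mathbb P\big(\lambda_{\max}\le 2+t(\sigma W)^{-4/5}\big)\longrightarrow F_\ell(t)=\prod_{i\ge1}\Big(e^{-\ell(a_{-i}-b_i)}\prod_{l\ge0}\frac{a_l-b_i}{a_l-a_{-i}}\Big)\,\det(I+\mathsf K_\ell).$$
Here $(a_k)_{k\in\mathbb Z}$ and $(b_i)_{i\ge1}$ are the eigenvalues of $-\partial_y^2+y^3/3-ty$ on the real and on the imaginary axis. The kernel $\mathsf K_\ell$ is an explicit function of them (Definition 3.7).

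At the critical scale the boundary conditions matter. We treat the ordinary band $|x-y|\le W$ on an interval, with complex Gaussian entries. We do not determine the law for the periodic band of [Sod10, LZ24], nor for real entries.

The closest work on the solvable side concerns a continuum analogue, the Schrödinger operator with matrix white noise. Its Riccati flow is the matrix diffusion in a cubic potential of Allez and Dumaz [AD15]. Fyodorov and Le Doussal [FLD26] (see also [Fyo26]) reduce this flow to free fermions with an invariant space of polynomials and compute the density of states. They conjecture that its edge limit agrees with Sodin's subcritical one-point function. Proposition 2.1 below is a discrete counterpart of that reduction. Fermions in a cubic potential also arise in the double scaling limit of Marinari and Parisi [MP90]. Our use of a commuting differential operator goes back to Slepian and Pollak [SP61]. The comparison of variance profiles follows the moment method of [Sos99, FS10, Sod10, LZ26], organised by the decomposition of labelled maps in [CMS09].

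**Organisation of the article.** The Ginibre chain is solved in §2. In §3 we introduce the cubic oscillator, define $F_\ell$ and take the critical limit. In §4 we transfer the result to general profiles.

### 1.1. Notation and preliminary notions

*The two models.* Let $\bar S$ be a symmetric stochastic kernel on $\mathbb Z$. We consider Hermitian matrices $H=(H_{xy})_{1\le x,y\le N}$ whose entries are centred Gaussian, independent up to symmetry and circularly symmetric off the diagonal, with $\mathbb E|H_{xy}|^2=\bar S(x,y)$.

- The *band matrix with profile $\varphi$* has $\bar S(x,y)=\varphi((x-y)/W)/\sum_{j}\varphi(j/W)$. Here $\varphi$ is an even probability density of bounded variation supported in $[-1,1]$. We put $\sigma^2=\int s^2\varphi(s)\,ds$ and $d=\sigma W$.
- The *Ginibre chain* has $N=dL$ and $\bar S(x,y)=\frac1{2d}\mathbf 1\{|\lceil x/d\rceil-\lceil y/d\rceil|=1\}$. Its blocks above the diagonal are $A_n/\sqrt{2d}$, $1\le n<L$, where the $A_n$ have independent standard complex Gaussian entries.

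We write $\Delta$ for the Vandermonde determinant and $\mathcal W(f,g)=fg'-f'g$. We use standard singular Sturm–Liouville theory [Zet05].

*Liouville–Green approximation.* For the equation $g''=(V_0+V_1)g$ along a path on which $V_0\ne0$, the *error integral* is
$$\mathcal E=\int\big|V_0^{-1/4}(V_0^{-1/4})''-V_1V_0^{-1/2}\big|\,|dx|.$$
Let $\Xi$ be a primitive of a branch of $\sqrt{V_0}$ whose real part increases towards the end of the path. Let $\mathcal E(x)<\infty$ be the error integral from $x$ to that end. By [Olv74, Ch. 6, Theorem 11.1], there is a solution
$$g=V_0^{-1/4}e^{-\Xi}(1+\epsilon),\qquad |\epsilon|,\ |V_0^{-1/2}\epsilon'|\le e^{\mathcal E(x)}-1. \tag{1.1}$$
It is constructed by successive approximations, and so depends holomorphically on parameters. On a real interval where $V_0<0$, the Prüfer substitution shows that a nonzero real solution has $\pi^{-1}\int\sqrt{-V_0}+O(1+\mathcal E)$ zeros.

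## 2. A Wishart recursion and its exact solution

In this section $H$ is the Ginibre chain, with $d\ge2$. For $z>0$ we compute
$$P_L(z):=\mathbb P\big(\lambda_{\max}(H)<\sqrt{z/2d}\big).$$
We first write it as the survival probability of a Markov chain, and then diagonalise that chain.

### 2.1. Markov dynamics of the Schur complements

Set
$$k(x,y)=(1-x)^de^{-z(1-x)y},\qquad \bar Kf(x)=\int_0^\infty k(x,y)f(y)\,dy,\qquad Kf(x)=\int_0^1k(x,y)f(y)\,dy.$$
Let $\mathcal V$ be the space of polynomials of degree less than $d$. It is preserved by $\bar K$, since for $x<1$
$$\bar Kx^j=j!\,z^{-j-1}(1-x)^{d-1-j}. \tag{2.1}$$
Let $\mathcal T$ send a function to its Taylor polynomial of degree $d-1$ at $0$.

**Proposition 2.1.** *We have* $P_L(z)=\det(\mathcal TK^{L-1}|_{\mathcal V})\big/\det(\bar K|_{\mathcal V})^{L-1}$.

*Proof.* The successive Schur complements of $\sqrt z-\sqrt{2d}\,H$ are $\sqrt z(I-X_n)$, where
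$$X_1=0,\qquad X_{n+1}=z^{-1}A_n^*(I-X_n)^{-1}A_n.$$
Hence $P_L(z)$ is the probability that $X_n<I$ for all $n\le L$.

Given $X_n<I$, the matrix $X_{n+1}$ has the same eigenvalues as $T_{(z(I-X_n))^{-1}}(A_nA_n^*)$. The latter has density proportional to $e^{-z\operatorname{tr}[(I-X_n)Y]}$ on positive definite $Y$. Suppose that $X_n$ has distinct eigenvalues $x_i$. By the Harish-Chandra–Itzykson–Zuber formula, the ordered eigenvalues of $X_{n+1}$ have density
$$\frac1{\det(\bar K|_{\mathcal V})}\,\frac{\Delta(y)}{\Delta(x)}\,\det[k(x_i,y_j)],$$
where the normalisation follows from Andréief's identity. Thus the eigenvalues form a Markov chain, whose kernel is a Doob transform.

By Andréief's identity again, this chain, started at $x$, stays in $[0,1)^d$ for $n$ steps with probability
$$\frac{\det[(K^nx^{j-1})(x_i)]_{i,j=1}^d}{\det(\bar K|_{\mathcal V})^n\,\Delta(x)}.$$
The Wishart law is continuous in its covariance in total variation, so we may let $x\to0$. ∎

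### 2.2. A commuting differential operator

Let $m(x)=(1-x)^{-d}e^{-zx}$ and $p(x)=x(1-x)m(x)$, and define
$$\mathcal Lf=-m^{-1}(pf')'+z(d-1)xf.$$
Direct computation gives
$$\mathcal Lx^j=-j^2x^{j-1}+j(j+1-d+z)x^j+z(d-1-j)x^{j+1}, \tag{2.2}$$
$$m^{1/2}\mathcal Lm^{-1/2}=-\partial\,x(1-x)\,\partial+U-\frac{z-d}2,\qquad U(x)=\frac{x\,(d+z(1-x))^2}{4(1-x)}. \tag{2.3}$$

The equation $\mathcal Lf=\lambda f$ has exponents $0,0$ at $x=0$ and $0,d$ at $x=1$. At infinity it has solutions that behave like $x^{d-1}$ and like $e^{zx}/x$. Let $\chi_\lambda$ be the solution analytic at $0$ with $\chi_\lambda(0)=1$, and define the entire functions
$$D(\lambda)=\lim_{x\uparrow1}\chi_\lambda(x),\qquad\beta(\lambda)=\lim_{x\to-\infty}(1-x)^{1-d}\chi_\lambda(x).$$
We attach three sets of eigenvalues to $\mathcal L$.

- On $L^2((0,1),m)$, with boundedness imposed at $0$, the operator $\mathcal L$ is positive and self-adjoint with discrete spectrum. Its eigenvalues $\lambda_1<\lambda_2<\cdots$ are the zeros of $D$.
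- The same is true of $-\mathcal L$ on $L^2((-\infty,0),m)$. If its eigenvalues are $\nu_i>0$, the zeros of $\beta$ are the $-\nu_i$.
- By (2.2), $\mathcal L$ preserves $\mathcal V$. Let $q_1,\dots,q_d\in\mathbb C$ be its eigenvalues there, and let $Q(\lambda)=\prod_j(\lambda-q_j)$.

We call $z$ *regular* if the $q_j$ are distinct. As $z\to\infty$, the matrix $z^{-1}\mathcal L|_{\mathcal V}$ tends to a triangular matrix with diagonal $0,\dots,d-1$. Hence all but finitely many $z$ are regular. **We assume from now on that $z$ is regular.** The functions $\chi_{q_j}$ then form a basis of $\mathcal V$.

**Lemma 2.2.** *We have $D(\lambda)=D(0)\prod_k(1-\lambda/\lambda_k)$ and $\beta(\lambda)=\beta(0)\prod_i(1+\lambda/\nu_i)$, with $\beta(0)>0$.*

*Proof.* The function $\chi_\lambda$ is positive on $(0,1)$ for $\lambda\le0$, and on $(-\infty,0)$ for $\lambda\ge0$. In both cases, differentiating the equation in $\lambda$ gives
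$$\partial_\lambda\log\chi_\lambda(x)=-\int_0^xm(r)\chi_\lambda(r)^2\int_r^x\frac{ds}{p(s)\chi_\lambda(s)^2}\,dr.$$
As $x\uparrow1$ or $x\to-\infty$, the right-hand side becomes, up to sign, the integral of the diagonal of the Green function. By Mercer's theorem, $D'/D=\sum_k(\lambda-\lambda_k)^{-1}$ and $\beta'/\beta=\sum_i(\lambda+\nu_i)^{-1}$. ∎

**Lemma 2.3.** *For all $k$ and $j$,*
$$K\chi_{\lambda_k}=\frac{\chi_{\lambda_k}}{z\beta(\lambda_k)},\qquad\bar K\chi_{q_j}=\frac{\chi_{q_j}}{z\beta(q_j)}.$$
*Moreover, with $c_d=(-1)^{d-1}(d-1)!\,z^{1-d}$,*
$$D(q_j)=c_d\,\beta(q_j)^2\ne0. \tag{2.4}$$

*Proof.* The function $\kappa(x,y)=k(x,y)/m(y)=(1-x)^d(1-y)^de^{zxy}$ satisfies
$$\mathcal L_x\kappa=\big[z^2xy(1-x)(1-y)+(d+2)zxy-z(x+y)+d\big]\kappa=\mathcal L_y\kappa.$$
We integrate this against $fm\,dy$, over $(0,1)$ for $f=\chi_{\lambda_k}$ and over $(0,\infty)$ for $f=\chi_{q_j}$. The boundary terms $p\,\mathcal W(\kappa,f)$ vanish. In the second case there is no singularity at $y=1$, since $k(x,\cdot)$ and $f$ are smooth.

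Hence $Kf$, respectively $\bar Kf$, solves the same equation as $f$. It is analytic at $0$, so it is a multiple of $f$. As $x\to-\infty$ it is asymptotic to $(1-x)^{d-1}/z$. This identifies the multiple and shows that $\beta(q_j)\ne0$.

The coefficient of $x^{d-1}$ in $\chi_{q_j}$ is $(-1)^{d-1}\beta(q_j)$. Evaluating $\bar K\chi_{q_j}$ at $x=1$ by (2.1) gives (2.4). ∎

### 2.3. The law of the largest eigenvalue

**Theorem 2.4.** *For $L\ge3$ and regular $z$,*
$$P_L(z)=\sum_{S\subset\{1,2,\dots\},\ |S|=d}\left(\frac{\prod_j\beta(q_j)}{\prod_{k\in S}\beta(\lambda_k)}\right)^{L-1}\prod_{l\notin S}\frac{\prod_j(\lambda_l-q_j)}{\prod_{k\in S}(\lambda_l-\lambda_k)}, \tag{2.5}$$
*and the series converges absolutely.*

*Proof.* Green's identity gives $(\lambda-\lambda_k)\int_0^1\chi_\lambda\chi_{\lambda_k}m=C_kD(\lambda)$, where $C_k$ does not depend on $\lambda$. Therefore
$$\frac{\int_0^1\chi_{q_j}\chi_{\lambda_k}m}{\int_0^1\chi_{\lambda_k}^2m}=\frac{D(q_j)}{(q_j-\lambda_k)D'(\lambda_k)}.$$
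The function $K\chi_{q_j}$ belongs to $L^2(m)$, and $m(x)k(x,y)$ is symmetric. Expanding in eigenfunctions, we get for $n\ge2$
$$K^n\chi_{q_j}=\sum_k(z\beta(\lambda_k))^{-n}\frac{D(q_j)}{(q_j-\lambda_k)D'(\lambda_k)}\,\chi_{\lambda_k}.$$
Since $\mathcal TK$ is bounded on $L^2(m)$, we may apply $\mathcal T$ termwise. The resulting series converges absolutely by the Cauchy–Schwarz inequality.

By (2.2), $\mathcal T\chi_\lambda$ is a polynomial in $\lambda$ of degree less than $d$. Lagrange interpolation gives
$$\mathcal T\chi_\lambda=\sum_i\frac{Q(\lambda)}{(\lambda-q_i)Q'(q_i)}\,\chi_{q_i}.$$
We now expand $\det(\mathcal TK^n|_{\mathcal V})$ in the basis $(\chi_{q_j})$ by the Cauchy–Binet formula. For a given $S$, write $D=D_SD^S$ with $D_S(\lambda)=\prod_{k\in S}(\lambda-\lambda_k)$. The two matrices
$$\left[\frac{Q(\lambda_k)}{(\lambda_k-q_i)Q'(q_i)}\right]_{i\le d,\,k\in S},\qquad\left[\frac{D_S(q_j)}{(q_j-\lambda_k)D_S'(\lambda_k)}\right]_{k\in S,\,j\le d}$$
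pass between two Lagrange bases, so they are mutually inverse. The term indexed by $S$ is thus
$$\prod_{k\in S}(z\beta(\lambda_k))^{-n}\cdot\frac{\prod_jD^S(q_j)}{\prod_{k\in S}D^S(\lambda_k)}.$$
Proposition 2.1 and Lemmas 2.2 and 2.3 now give (2.5). ∎

The coefficients in (2.5) are a $d$-particle version of those in the classical expansion of a diffusion hitting time [Ken80].

**Corollary 2.5.** *We have $\prod_j|\beta(q_j)|\le\prod_{k\le d}\beta(\lambda_k)$.*

*Proof.* Since $\beta$ is strictly increasing on $(0,\infty)$, the term $S=\{1,\dots,d\}$ dominates (2.5) as $L\to\infty$. Its coefficient is nonzero by (2.4), and $P_L(z)\le1$. ∎

## 3. The critical limit

We now let $d\to\infty$ in (2.5). At $z=8d$ the potential $U$ has a stationary inflection point at $x=3/4$, near which $\mathcal L$ resembles a cubic oscillator. This describes the $\lambda_k$ and $q_j$ near the corresponding energy. We will use (2.4) and Corollary 2.5 to show that the lower ones cancel in pairs.

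### 3.1. The cubic oscillator

Consider the equation
$$-\psi''+(y^3/3-ty)\psi=\zeta\psi, \tag{3.1}$$
and put $\xi(y)=\frac2{5\sqrt3}y^{5/2}-\sqrt3\,ty^{1/2}$. We quote the following facts from Sibuya [Sib75]; see also [Shi05].

For $-2\le j\le2$ there is a unique solution with
$$\psi_j(y)\sim3^{1/4}y^{-3/4}e^{-(-1)^j\xi(y)}\qquad\text{as }y\to\infty,\quad|\arg y-2\pi j/5|<3\pi/5. \tag{3.2}$$
Powers are computed with this determination of $\arg y$, and (3.2) may be differentiated. The values $\psi_j(0)$ and $\psi_j'(0)$ are entire in $\zeta$, of order at most $5/6$. For fixed $t\in\mathbb C$, as $\zeta\to\infty$ in a closed subsector of $|\arg(-\zeta)|<\pi$,
$$\log\psi_0(0)\sim c_*(-\zeta)^{5/6},\qquad\psi_0'(0)/\psi_0(0)\sim-(-\zeta)^{1/2}, \tag{3.3}$$
with $c_*>0$. Finally, $\mathcal W(\psi_1,\psi_{-1})$ has infinitely many zeros in $\zeta$ and does not vanish identically.

Fix $t\in\mathbb R$ and define
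$$\mathcal A(\zeta)=\frac1{2i}\mathcal W(\psi_0,\psi_2-\psi_{-2}),\qquad\mathcal B(\zeta)=\mathcal W(\psi_1,\psi_{-1}).$$
The zeros of $\mathcal B$ are the eigenvalues of (3.1) on the imaginary axis. The zeros of $\mathcal A$ are the eigenvalues of the self-adjoint realisation on $\mathbb R$ with boundary condition
$$\psi(y)=\text{const}\cdot|y|^{-3/4}\big(\cos(\xi(|y|)+\pi/4)+o(1)\big),\qquad y\to-\infty.$$
In particular, they are real, simple and unbounded above.

**Lemma 3.1.** *(i) At every zero of $\mathcal B$ we have $\mathcal A=1$.*

*(ii) There is a sequence of real points $r\to-\infty$, called* separating points*, with $|\mathcal A(r)|\ge e^{c|r|^{5/6}}\ge4$ and with exactly one zero $a$ of $\mathcal A$ between consecutive ones. The gaps between these zeros are of order $|a|^{1/6}$. The equation $\mathcal A=1$ has a real solution within $e^{-c|a|^{5/6}}$ of each of them.*

*Proof.* By (3.2),
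$$\mathcal W(\psi_0,\psi_{\pm1})=\mathcal W(\psi_{\pm2},\psi_{\pm1})=2,\qquad\mathcal W(\psi_2,\psi_{-2})=-2i.$$
If $\mathcal B=0$, these relations give successively $\psi_1=\psi_{-1}$, $\psi_2-\psi_{-2}=i\psi_1$ and $\mathcal A=1$.

On the real axis, $\mathcal A=\operatorname{Im}\mathcal W(\psi_0,\psi_2)$. With $\omega=e^{2\pi i/5}$, we have
$$\psi_2(y;t,\zeta)=e^{-3\pi i/5}\psi_0(\omega^{-2}y;\omega t,\omega^{-1}\zeta).$$
By (3.3), the logarithmic derivatives of $\psi_0$ and $\psi_2$ at $0$ are asymptotically opposite when $|\arg(-\zeta)|\le\pi/2$. In that sector we therefore have
$$\log\mathcal W(\psi_0,\psi_2)\sim c_*(1+e^{-i\pi/3})(-\zeta)^{5/6}.$$
Cauchy's estimates allow us to differentiate this on the negative axis. Thus $\mathcal A=e^{\varrho}\sin\vartheta$ there, with $\varrho\asymp|\zeta|^{5/6}$ and $\vartheta'\asymp|\zeta|^{-1/6}$ as $\zeta\to-\infty$. All the claims in (ii) follow on taking the sufficiently negative points where $|\sin\vartheta|=1$. ∎

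### 3.2. Local asymptotics of the spectra

For the rest of §3, let $d\to\infty$ with regular
$$z=8d(1+\tau),\qquad d^{4/5}\tau\to t.$$
Put $\lambda_c=U(3/4)-(z-d)/2\sim27d^2/4$, and change variables by
$$\lambda=\lambda_c+3d^{4/5}\zeta,\qquad x=\tfrac34+\delta y,\qquad\delta=\tfrac14d^{-2/5}.$$
We write $\hat\lambda_k$, $\hat q_j$ and $-\Lambda$ for the values of $\zeta$ at $\lambda_k$, $q_j$ and $0$. Thus $\Lambda\asymp d^{6/5}$.

If $\mathcal Lf=\lambda f$, then (2.3) shows that $g=\sqrt p\,f$ solves $g''=(V_0+V_1)g$, where
$$V_0=\frac{U(x)-U(3/4)-3d^{4/5}\zeta}{x(1-x)}=\frac{z^2\,\Pi(x)}{4x(1-x)^2},\qquad V_1=-\frac1{4x^2(1-x)^2},$$
and $\Pi$ is a monic cubic. From the identity
$$\frac{4U(x)}{d^2}=27+\frac{(4x-3)^3}{1-x}+16\tau x(9-8x)+64\tau^2x(1-x)$$
we obtain, locally uniformly in $(y,\zeta)$,
$$\delta^2V_0\to y^3/3-ty-\zeta. \tag{3.4}$$
For bounded $\zeta$, the roots of $\Pi$ are therefore within $O(\delta)$ of $3/4$.

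We use the branch $\sqrt{V_0}=\frac z2(1-x)^{-1}\sqrt{\Pi/x}$, where $\sqrt{\Pi/x}\sim x$ at infinity. It has residue $-d/2$ at $1$, and equals $-z/2+d/(2x)+O(x^{-2})$ at infinity. Hence, on a positively oriented loop that surrounds $0$ and the roots of $\Pi$ but not $1$,
$$\oint\sqrt{V_0}\,dx=2\pi i\,d. \tag{3.5}$$

**Lemma 3.2.** *Locally in $\mathbb C$, and with multiplicities, the points $\hat\lambda_k$ converge to the zeros of $\mathcal A$ and the points $\hat q_j$ converge to the zeros of $\mathcal B$.*

*Proof.* Restrict $\zeta$ to a fixed disc and take $M$ large. Let $\gamma_0=[3/4,1)$. Let $\gamma_{\pm1}$ and $\gamma_{\pm2}$ be the rays from $3/4$ with angles $\pm3\pi/10$ and $\pm4\pi/5$.

*Five solutions.* On a ray of angle $\theta\in(0,\pi)$, for $|y|\ge M$, we have
$$\arg(\sqrt{V_0}\,dx)=\tfrac52\theta-\tfrac12\arg x-\arg(1-x)+O(1/M).$$
Up to $O(1/M)$, this lies in $[2\theta,\pi+\frac32\theta]$. It follows that $(-1)^j\operatorname{Re}\int\sqrt{V_0}$ increases along $\gamma_j$ for $j\neq0$. The same is clear for $j=0$.

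The error integral from $y$ to the end of $\gamma_j$ is $O(|y|^{-5/2}+d^{-1})$. Indeed, with $s=|x-3/4|$, its integrand is $O(d^{-1}s^{-2}\max(s^{-3/2},1))$. Near $x=1$ this uses the fact that $V_0^{1/4}(V_0^{-1/4})''$ and $V_1$ have the same double pole.

On $\{|y|\ge M\}$, slit along $(-\infty,3/4]$ and $[1,\infty)$, choose a primitive $\Xi$ of $\sqrt{V_0}$. We normalise it to agree at $y=M$ with the primitive of $\sqrt{y^3/3-ty-\zeta}$ that equals $\xi(y)+o(1)$ at infinity. By (1.1) there are solutions
$$g_j=(\delta^2V_0)^{-1/4}e^{-(-1)^j\Xi}\big(1+O(|y|^{-5/2}+d^{-1})\big)\quad\text{on }\gamma_j,$$
whose relative error vanishes at the end of $\gamma_j$. As functions of $y$, they have bounded Cauchy data at $|y|=M$. By (3.4), every limit point solves (3.1), and it satisfies (3.2) along the ray. Hence $g_j\to\psi_j$ locally uniformly in $(y,\zeta)$.

*The function $D$.* Along the loop in (3.5), each of $p^{-1/2}$ and $V_0^{-1/4}$ changes sign, while $e^{-\Xi}$ is unchanged. So $g_{\pm2}/\sqrt p$ are the continuations, above and below $0$, of one and the same solution $f$ on $(-\infty,0)$. This solution decays at $-\infty$.

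Since $\operatorname{Re}\lambda>0$, we have $\beta(\lambda)\ne0$, and $f$ is not a multiple of $\chi_\lambda$. It therefore contains a nonzero multiple of $\chi_\lambda\log(-x)$. Thus $g_2-g_{-2}$ is a nonzero multiple of $\sqrt p\,\chi_\lambda$. As $g_0/\sqrt p$ has exponent $d$ at $1$, the Wronskian $\mathcal W(g_0,g_2-g_{-2})$ is a nonvanishing holomorphic multiple of $D(\lambda)$.

*The function $Q$.* Up to nonzero factors, $g_{\pm1}/\sqrt p$ are the continuations, above and below $1$, of the solution $f\sim x^{d-1}$ on $(1,\infty)$. Let $f_1\sim(1-x)^d$ be the solution of exponent $d$ at $1$. By the Frobenius recursion,
$$f=f(1)\,\tilde Q(\lambda)\,f_1\log(x-1)+(\text{a function analytic at }1),$$
where $\tilde Q$ is a polynomial of degree exactly $d$. It vanishes at each $q_j$, because $\chi_{q_j}$ is a polynomial with $\chi_{q_j}(1)\ne0$. So $\tilde Q$ is a constant multiple of $Q$, and $\mathcal W(g_1,g_{-1})$ is a nonvanishing holomorphic multiple of $f(1)^2Q(\lambda)$.

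If $f(1)$ were zero, $|m|^{1/2}f$ would be an eigenfunction of (2.3) on $(1,\infty)$ that vanishes at both ends. Both $x(1-x)$ and $U$ are nonpositive there, so $\lambda+(z-d)/2$ would be negative. This is false for large $d$.

Hurwitz's theorem now gives both claims. ∎

**Lemma 3.3.** *For all real $\zeta$ and all large $d$,*
$$\big|\#\{k:\hat\lambda_k<\zeta\}-d\big|\le C(1+|\zeta|)^{5/6}.$$

*Proof.* Comparing (2.3) with the Legendre operator gives $\lambda_k+(z-d)/2\ge k(k-1)$. This proves the claim for $|\zeta|\ge c_0d^{6/5}$, for any fixed $c_0>0$.

For smaller $|\zeta|$, Rouché's theorem places the roots of $\Pi$ within $\rho/2$ of $3/4$, where $\rho=C\delta(1+|\zeta|)^{1/3}$. We choose $c_0$ so that $\rho\le1/8$. By oscillation theory, we must count the zeros of $\chi_\lambda$ in $(0,1)$.

- In $(0,d^{-2}]$ there are $O(1)$ zeros, by comparison with Bessel's equation.
- In $[3/4-\rho,3/4+\rho]$ there are $O(d\rho^{5/2})$ zeros, since $|V_0+V_1|\le Cd^2\rho^3$.
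- In $(3/4+\rho,1)$ there is at most one zero, by (2.3), since $V_0>0$ there.
- On $(d^{-2},3/4-\rho)$ the error integral is $O(1)$. The number of zeros is thus $\pi^{-1}\int_0^{3/4-\rho}\sqrt{-V_0}+O(1)$.

Collapse the loop in (3.5) onto $[0,3/4-\rho]$ and the circle $|x-3/4|=\rho$. This shows that the last number is $d+O(d\rho^{5/2})$. Finally, $d\rho^{5/2}\asymp(1+|\zeta|)^{5/6}$. ∎

We normalise the two entire functions by
$$\hat\beta(\zeta)=\frac{\beta(\lambda)}{\beta(\lambda_c)},\qquad\hat D(\zeta)=\frac{D(\lambda)}{c_d\beta(\lambda_c)^2},\qquad\text{and put }\varepsilon=\hat\beta'(0).$$
By (2.4), every $\hat q_j$ is a zero of $\hat D-\hat\beta^2$.

**Lemma 3.4.** *We have $\varepsilon\sim d^{-1/5}$. Locally uniformly, $\varepsilon^{-1}\log\hat\beta(\zeta)\to\zeta$ and $\hat D\to\mathcal A$.*

*Proof.* By Lemma 2.2 and (2.3), $\beta'(\lambda_c)/\beta(\lambda_c)$ is the trace of the inverse of $-\partial\,s(1+s)\,\partial+\tilde U$ on $s>0$. Here
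$$\tilde U(s)=U(3/4)-U(-s)=(1+o(1))\frac{d^2(3+4s)^3}{4(1+s)}$$
uniformly in $s$. Dirichlet–Neumann bracketing in the variable $2\operatorname{arsinh}\sqrt s$ gives the Weyl asymptotics
$$\frac{\beta'(\lambda_c)}{\beta(\lambda_c)}\sim\int_0^\infty\frac{ds}{2\sqrt{s(1+s)\tilde U(s)}}\sim\frac1d\int_0^\infty\frac{ds}{\sqrt s\,(3+4s)^{3/2}}=\frac1{3d}.$$
Hence $\varepsilon\sim d^{-1/5}$. Moreover,
$$\hat\beta(\zeta)=\prod_i(1+\varepsilon_i\zeta),\qquad0<\varepsilon_i<1/\Lambda,\qquad\sum_i\varepsilon_i=\varepsilon, \tag{3.6}$$
which gives the second claim.

Both $\hat D$ and $\mathcal A$ are products of genus zero. By Lemmas 3.2 and 3.3, suitable constant multiples of $\hat D$ converge to $\mathcal A$. To find the constant, take $\hat q_j$ converging to a zero $b$ of $\mathcal B$. Then $\hat D(\hat q_j)=\hat\beta(\hat q_j)^2\to1=\mathcal A(b)$. ∎

### 3.3. Pairing of the two spectra

For a separating point $r$, let $\Gamma_r$ be the circle through $r$ with centre $-\Lambda$. Put $\eta_r=|r|/|\mathcal A(r)|$, so that $\eta_r\to0$ as $r\to-\infty$.

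**Proposition 3.5.** *Let $r$ be a sufficiently negative separating point, and let $d$ be large depending on $r$.*

*(i) The circle $\Gamma_r$ encloses equally many $\hat q_j$ and $\hat\lambda_k$. The remaining $\hat q_j$ converge to the zeros of $\mathcal B$ with real part greater than $r$, of which there are finitely many.*

*(ii) With products taken over the enclosed points, and with absolute implied constants,*
$$\frac{\prod\hat\beta(\hat q_j)}{\prod\hat\beta(\hat\lambda_k)}=e^{O(\varepsilon\eta_r)}, \tag{3.7}$$
$$\frac{\prod(w-\hat q_j)}{\prod(w-\hat\lambda_k)}=e^{O(\eta_r/\operatorname{dist}(w,\Gamma_r))}\times\begin{cases}1,&w\text{ outside }\Gamma_r,\\1-\hat\beta(w)^2/\hat D(w),&w\text{ inside }\Gamma_r.\end{cases} \tag{3.8}$$

*Proof.* Call the zeros of $\hat D-\hat\beta^2$, counted with multiplicity, *roots*. We first prove (ii) with all the enclosed roots in place of the $\hat q_j$. We then show that every enclosed root is one of the $\hat q_j$.

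*Step 1: the enclosed roots.* Let
$$\Omega_r=\{\zeta:|\zeta+\Lambda|\ge r+\Lambda,\ \operatorname{Re}\zeta\le r\},$$
a set that contains $\Gamma_r$. Since $\hat\lambda_k>-\Lambda$, we have $|\zeta-\hat\lambda_k|\ge|r-\hat\lambda_k|$ on $\Omega_r$ for all $k$. If $\hat\lambda_k>r$, we also have $|\zeta-\hat\lambda_k|^2\ge|r-\hat\lambda_k|^2+|\zeta-r|^2$. Applying the second inequality to two of the $\hat\lambda_k$ in $(r,|r|)$, we get
$$|\hat D(\zeta)|\ge\tfrac12|\mathcal A(r)|\Big(1+\frac{|\zeta-r|^2}{4r^2}\Big)\ge2\qquad\text{on }\Omega_r. \tag{3.9}$$
In particular, $\oint_{\Gamma_r}|\hat D|^{-1}|d\zeta|\le C\eta_r$.

The Taylor coefficients of $\hat\beta$ at $-\Lambda$ are positive. So on and inside $\Gamma_r$ we have
$$|\hat\beta|\le\hat\beta(r)\le1,\qquad|\hat\beta'|\le\varepsilon.$$
By Rouché's theorem, $\Gamma_r$ encloses equally many roots $\rho$ and points $\hat\lambda_k$. Put $h=\log(1-\hat\beta^2/\hat D)$ on $\Gamma_r$, so that $|h|\le2|\hat\beta|^2/|\hat D|$. For $w$ outside $\Gamma_r$, the argument principle gives
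$$\frac{\prod(w-\rho)}{\prod(w-\hat\lambda_k)}=\exp\Big(\frac1{2\pi i}\oint_{\Gamma_r}\frac{h(\zeta)}{w-\zeta}\,d\zeta\Big). \tag{3.10}$$
Continuing $w$ to the inside multiplies the right-hand side by $1-\hat\beta(w)^2/\hat D(w)$. This is (3.8) for the roots.

The extra factor is $1$ at a zero of $\hat\beta$, so (3.10) holds at all such zeros. (If one lies on $\Gamma_r$, move the circle slightly.) Taking the product over them,
$$\frac{\prod\hat\beta(\rho)}{\prod\hat\beta(\hat\lambda_k)}=\exp\Big(-\frac1{2\pi i}\oint_{\Gamma_r}\frac{\hat\beta'}{\hat\beta}\,h\,d\zeta\Big)=e^{O(\varepsilon\eta_r)}. \tag{3.11}$$

*Step 2: an energy inequality.* Define the energy $\mathfrak e(\zeta)=\varepsilon^{-1}\log|\hat\beta(\zeta)|$. It converges locally uniformly to $\operatorname{Re}\zeta$.

Roots inside $\Gamma_r$ have energy at most $\mathfrak e(r)$, and roots outside have energy at least $\mathfrak e(r)$. To see the latter, use (3.6) if $\operatorname{Re}\rho>r$. Otherwise $\rho\in\Omega_r$, and $|\hat\beta(\rho)|^2=|\hat D(\rho)|\ge2$.

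By Lemmas 3.1–3.3, $\hat\lambda_d$ is bounded. Fix a separating point $r_0$ below it to which Step 1 applies. Then $\Gamma_{r_0}$ encloses $d-J$ roots, with $0\le J\le C$. Let $\mathcal I$ consist of the enclosed roots that remain after the $\hat q_j$ are removed, and let $\mathcal O$ consist of the $\hat q_j$ outside. Thus $|\mathcal O|=|\mathcal I|+J$.

Corollary 2.5 says that $\sum_j\mathfrak e(\hat q_j)\le\sum_{k\le d}\mathfrak e(\hat\lambda_k)$. Together with (3.11), this gives
$$\sum_{\rho\in\mathcal O}\big(\mathfrak e(\rho)-\mathfrak e(r_0)\big)+\sum_{\rho\in\mathcal I}\big(\mathfrak e(r_0)-\mathfrak e(\rho)\big)\le C.$$
Every summand is nonnegative. So there is a constant $C_1$, independent of $d$, such that $\mathfrak e\ge-C_1$ on $\mathcal I$ and $\mathfrak e(\hat q_j)\le C_1$ for all $j$.

*Step 3: conclusion.* Take $r<\min(r_0,-C_1-1)$. No element of $\mathcal I$ lies inside $\Gamma_r$, so the enclosed roots are exactly the enclosed $\hat q_j$. This proves (ii) and the first claim of (i).

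Consider a $\hat q_j$ outside $\Gamma_r$. It satisfies $|\hat D(\hat q_j)|\le e^{2C_1\varepsilon}<2$, so $\operatorname{Re}\hat q_j>r$ by (3.9). By (3.6) and the energy bound, $\operatorname{Re}\hat q_j\le C_1+1$. Now $|\hat D(s+iv)|$ increases with $|v|$, and $|\mathcal A(s+iv)|\to\infty$ as $|v|\to\infty$, uniformly for bounded $s$. So $\operatorname{Im}\hat q_j$ is bounded too.

Locally, $\Gamma_r$ tends to the line $\operatorname{Re}\zeta=r$. On that line $|\mathcal A|\ge4$, and hence $\mathcal B\ne0$. Lemma 3.2 completes the proof of (i). ∎

**Corollary 3.6.** *The zeros of $\mathcal B$ can be listed, with multiplicity, as $b_1,b_2,\dots$ with nonincreasing real parts. There is a unique increasing enumeration $(a_k)_{k\in\mathbb Z}$ of the zeros of $\mathcal A$ for which $\sum_{i\ge1}|a_{-i}-b_i|<\infty$. For this enumeration, $\hat\lambda_{d+1+k}\to a_k$ for every $k$.*

*Proof.* Let $J(r)$ be the number of zeros of $\mathcal B$ with real part greater than $r$. By Proposition 3.5, exactly $d-J(r)$ of the $\hat\lambda_k$ lie below $r$. So $\hat\lambda_{d+1+k}\to a_k$ if we let $a_{-J(r)}$ be the first zero of $\mathcal A$ above $r$. In particular, this enumeration does not depend on $r$.

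It follows that the strip between two consecutive, sufficiently negative separating points contains one zero $a_{-i}$ and exactly one zero of $\mathcal B$, namely $b_i$. The real solution of $\mathcal A=1$ near $a_{-i}$ is a limit of enclosed roots, hence of points $\hat q_j$. It therefore equals $b_i$. Summability and uniqueness now follow from Lemma 3.1(ii). ∎

### 3.4. The crossover distribution

**Definition 3.7.** For $t\in\mathbb R$, set
$$\Phi(\zeta)=\prod_{i\ge1}\frac{\zeta-b_i}{\zeta-a_{-i}},\qquad\Psi(\zeta)=\Phi(\zeta)\prod_{l\ge0}\frac{a_l-\zeta}{a_l-a_{-1}}.$$
Let $\mathcal C_-$ be a simple contour from $-\infty-i$ to $-\infty+i$, horizontal outside a compact set, that crosses the real axis once, between $a_{-1}$ and $a_0$. Let $\mathcal C_+$ be a simple contour, oriented downwards and vertical outside a compact set, that separates $a_0,a_1,\dots$ from $\mathcal C_-$ and from all the $b_i$. Such a contour exists by Lemma 3.1(i). For $\ell>0$, define
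$$\mathsf K_\ell(v,v')=\frac1{(2\pi i)^2}\int_{\mathcal C_+}\frac{\Psi(v)e^{\ell v}}{\Psi(w)e^{\ell w}}\,\frac{dw}{(w-v)(w-v')},\qquad v,v'\in\mathcal C_-,$$
$$F_\ell(t)=e^{-\ell\sum_{i\ge1}(a_{-i}-b_i)}\ \prod_{l\ge0}\Phi(a_l)\ \det(I+\mathsf K_\ell). \tag{3.12}$$
The determinant stands for its Fredholm series on $\mathcal C_-$. By Andréief's identity, this series is
$$\sum_{k\ge0}\frac1{k!^2}\int_{\mathcal C_-^k}\int_{\mathcal C_+^k}\det\Big[\frac1{w_i-v_j}\Big]^2\prod_{j=1}^k\frac{\Psi(v_j)e^{\ell v_j}}{\Psi(w_j)e^{\ell w_j}}\,\frac{dw_j\,dv_j}{(2\pi i)^2}. \tag{3.13}$$
Its convergence is part of the next proof.

**Theorem 3.8.** *Let $H$ be the Ginibre chain, with $d\to\infty$ and $L/d^{1/5}\to\ell\in(0,\infty)$. If $t_d\to t$, then*
$$\mathbb P\big(\lambda_{\max}(H)\le2+t_d\,d^{-4/5}\big)\to F_\ell(t).$$
*In particular, $F_\ell$ is continuous.*

*Proof.* By monotonicity, it suffices to show that $P_L(z)\to F_\ell(t)$ for regular $z$ as in §3.2. Put $n=L-1$ and $\alpha_k=\hat\lambda_{d+1+k}$. Then $n\varepsilon\to\ell$, and Lemma 3.3 gives $\alpha_l\ge cl^{6/5}-C$ for $l\ge0$. Define $\Phi_d$ and $\Psi_d$ as in Definition 3.7, with $\alpha_k$ and $\hat q_i$ in place of $a_k$ and $b_i$, and with $1\le i\le d$.

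*The leading term.* The term $S=\{1,\dots,d\}$ of (2.5) is
$$\prod_{i=1}^d\Big(\frac{\hat\beta(\hat q_i)}{\hat\beta(\alpha_{-i})}\Big)^n\prod_{l\ge0}\Phi_d(\alpha_l).$$
By (3.7) and (3.8), the points inside $\Gamma_r$ contribute a factor $e^{O(\eta_r)}$. The finitely many other $\hat q_i$ and $\alpha_{-i}$ converge. Letting $d\to\infty$ and then $r\to-\infty$, we obtain the prefactor in (3.12). The same argument shows that $\Psi_d\to\Psi$ locally uniformly away from the poles.

*The other terms.* Truncate (2.5) by keeping only $\lambda_1,\dots,\lambda_J$, both in the sum and in the product over $l$. Each remaining term is multiplied by
$$\prod_{l>J}\frac{\prod_{k\in S}(1-\lambda_k/\lambda_l)}{\prod_j(1-q_j/\lambda_l)}.$$
This factor is bounded uniformly in $S$ and tends to $1$ as $J\to\infty$. So the truncated sums converge to $P_L(z)$.

Let $D_J$ and $\Psi_{d,J}$ be the truncated products. Up to a factor independent of $S$, a term of the truncated sum equals
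$$\Delta\big((\lambda_k)_{k\in S}\big)^2\prod_{k\in S}\frac{\beta(\lambda_k)^{-n}}{Q(\lambda_k)D_J'(\lambda_k)}.$$
Suppose that $S$ is obtained from $\{1,\dots,d\}$ by removing points $v_1,\dots,v_k$ among the $\alpha_{-i}$ and adding points $w_1,\dots,w_k$ among the $\alpha_l$, $l\ge0$. Write the Vandermonde determinant in the Lagrange basis with nodes $\alpha_{-i}$. The ratio of this term to the leading one is then
$$\det\Big[\frac1{w_i-v_j}\Big]^2\prod_{j=1}^k\operatorname*{Res}_{v_j}\big(\Psi_{d,J}\hat\beta^n\big)\operatorname*{Res}_{w_j}\frac1{\Psi_{d,J}\hat\beta^n}.$$
By the residue theorem, for large $d$ the sum of these ratios is (3.13) with $\Psi_{d,J}\hat\beta^n$ in place of $\Psi e^{\ell\zeta}$. Here $\mathcal C_-$ is closed by a vertical segment at $\operatorname{Re}v=-\Lambda-1$.

*Domination.* Fix $r$ far to the left of $\mathcal C_+$. On $\mathcal C_+$, the function $1/\Phi_d$ is bounded by (3.8), and $|\hat\beta(w)|^n\ge\hat\beta(\operatorname{Re}w)^n\ge c$. The product over $l\ge0$ has modulus at least $c(1+|w|^2)$. Thus
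$$|\Psi_{d,J}(w)\hat\beta(w)^n|^{-1}\le C(1+|w|^2)^{-1}\qquad\text{on }\mathcal C_+.$$

On the part of the closed contour $\mathcal C_-$ with $|v|$ large, every $\hat\lambda_k$ is at distance at least $1$. Lemma 3.3 and the product formula for $\hat D$ give
$$|\hat D(v)|\ge\exp(-C|v|^{5/6}\log|v|).$$
Hence (3.8) gives $|\Psi_{d,J}(v)|\le\exp(C|v|^{5/6}\log|v|)$. By (3.6),
$$|\hat\beta(v)|\le\hat\beta(|v+\Lambda|-\Lambda)\le e^{\varepsilon(\operatorname{Re}v+3)}.$$
It follows that $|\Psi_{d,J}(v)\hat\beta(v)^n|\le Ce^{-\ell|v|/2}$ on this contour.

These bounds are uniform in $d$ and in large $J$. By Hadamard's inequality, the $k$-th term of the series is at most $C^kk^k/k!^2$. We may therefore let $J\to\infty$ and then $d\to\infty$ by dominated convergence.

Since the convergence holds along every sequence $t_d\to t$, the limit is continuous. ∎

## 4. General variance profiles

In this section we show that the band matrix and the Ginibre chain have the same critical limit. The proof expands the cumulants of the edge eigenvalues in maps, and checks that the limit of each term depends only on $\ell$.

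**Theorem 4.1.** *Let $H$ be the band matrix with profile $\varphi$. Suppose that $W\to\infty$ and $N/(\sigma W)^{6/5}\to\ell\in(0,\infty)$. Then, for every $t\in\mathbb R$,*
$$\mathbb P\big(\lambda_{\max}(H)\le2+t(\sigma W)^{-4/5}\big)\to F_\ell(t).$$
*Moreover, $F_\ell$ is a continuous probability distribution function.*

### 4.1. Trees and paths

We treat the two models together, and call a limit *universal* if it is the same for both. Put $\epsilon=d^{-1/5}$ and $I=\{1,\dots,N\}$, and let $S$ be the restriction of $\bar S$ to $I$.

Give the site $x$ the position $X(x)=\epsilon^6x$ in the band matrix, and $X(x)=\epsilon\lceil x/d\rceil$ in the chain. In both models, $\epsilon^6\sum_{x\in I}\delta_{X(x)}$ converges to Lebesgue measure on $[0,\ell]$. The position of the $\bar S$-walk has independent symmetric steps of size $O(\epsilon)$ and variance $\epsilon^2(1+o(1))$.

For $0<\bar\theta<1$, the kernel $\bar R=\bar S(1-\bar\theta\bar S)^{-1}$ satisfies
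$$\bar R(x,y)\le Cd^{-1}(1-\bar\theta)^{-1/2}. \tag{4.1}$$
If $1-\bar\theta\sim a\epsilon^2$ with $a>0$, then, uniformly in $x$ and $y$,
$$\epsilon^{-4}\bar R(x,y)=(2a)^{-1/2}e^{-\sqrt{2a}\,|X(x)-X(y)|}+o(1). \tag{4.2}$$
For the chain, both statements follow from the explicit Green function of simple random walk. For the band matrix, apply Fourier inversion to $\bar R-\bar S$. The symbol of $\bar S$ satisfies $|\hat S(k)|\le C/(1+d|k|)$ on $[-\pi,\pi]$, by summation by parts, and $1-\hat S(k)\ge c\min(1,d^2k^2)$. These bounds give (4.1), and give (4.2) by dominated convergence.

For $t>0$, put $E=2+\epsilon^4t$. Let $\mathfrak m_x(t)$ be the generating function of rooted plane trees with vertex labels in $I$ and root label $x$. A tree with $e$ edges has weight $E^{-2e-1}\prod_{\text{edges}}S$. Then $\mathfrak m_x=(E-(S\mathfrak m)_x)^{-1}$ on $I$, and we set $\mathfrak m_x=0$ off $I$.

Write $\mathfrak m=1-\epsilon^2u$, and denote $\partial_t$ by a dot. Termwise comparison with unrestricted labels gives
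$$\mathfrak m_x\le\bar{\mathfrak m}:=\tfrac12\big(E-\sqrt{E^2-4}\big),\qquad0\le\dot u_x\le\frac1{2\sqrt t}. \tag{4.3}$$

**Lemma 4.2.** *Let $\mathsf u_t>\sqrt t$ be the solution of $\frac12\mathsf u''=\mathsf u^2-t$ on $(0,\ell)$ that tends to $+\infty$ at both ends. If $X(x)\to X\in(0,\ell)$, then $u_x\to\mathsf u_t(X)$ and $\dot u_x\to\dot{\mathsf u}_t(X)$.*

*Proof.* By quadrature, the solution with minimum $u_0>\sqrt t$ lives on an interval whose length decreases continuously and strictly from $\infty$ to $0$ as $u_0$ increases. So $\mathsf u_t$ exists, is unique, and depends continuously on $(t,\ell)$.

On $I$ we have
$$\epsilon^{-2}(\bar S-1)u=\frac{u^2}{1-\epsilon^2u}-t,$$
while $u=\epsilon^{-2}$ off $I$. The right-hand side is increasing in $u\geq0$, so the maximum principle allows comparison with nonnegative subsolutions and supersolutions. For a large constant $B$, the function
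$$w=\sqrt t+B^2\big[(X+B\epsilon/2)^{-2}+(X(N)-X+B\epsilon/2)^{-2}\big]$$
satisfies $\epsilon^{-2}(\bar S-1)w\le w^2-t$ on $I$, and $w\ge\epsilon^{-2}$ at the sites outside $I$ that are reached in one step. Hence $u\le w$, and $u$ is bounded on compact subsets of $(0,\ell)$.

Now consider the smooth positive solution of $\frac12\mathsf u''=\mathsf u^2-t'$ on an interval, with a large finite value at both ends. By Taylor's formula, for large $d$ it is a supersolution if $t'>t$, and a subsolution if $0<t'<t$. We use the former on a compact subinterval of $(0,\ell)$ and the latter on an interval slightly larger than $[0,\ell]$.

Let the boundary value tend to infinity, then let $t'\to t$ and the intervals tend to $(0,\ell)$. This gives the first claim. The second follows from Vitali's theorem, since $|\dot u_x(t)|\le\dot u_x(\operatorname{Re}t)$ for complex $t$ with positive real part. ∎

**Lemma 4.3.** *For $t_1,t_2>0$, let $\theta$ be multiplication by $\mathfrak m(t_1)\mathfrak m(t_2)$, and let $R=\bar S(1-\theta\bar S)^{-1}$. Then $\epsilon^{-4}R(x,y)$ is bounded. It has a universal limit when $X(x)$ and $X(y)$ converge in $(0,\ell)$.*

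*Proof.* Take $\bar\theta=\bar{\mathfrak m}(t_1)\bar{\mathfrak m}(t_2)$, so that (4.2) holds with $a=\sqrt{t_1}+\sqrt{t_2}$. Then $R\le\bar R$, and
$$R(x,y)=\bar R(x,y)-\sum_{w\in\mathbb Z}R(x,w)(\bar\theta-\theta_w)\bar R(w,y).$$
Run the $\bar S$-walk from $x$. On arrival at $w$, discard it with probability $1-\bar\theta$ and stop it with probability $\bar\theta-\theta_w$. Then $R(x,w)(\bar\theta-\theta_w)$ is the probability that it is stopped at $w$.

By Donsker's theorem and Lemma 4.2, the law of the stopping position converges to the corresponding law for a Brownian motion. This motion is discarded at rate $a$, and is stopped at rate $\mathsf u_{t_1}+\mathsf u_{t_2}-a$ or at the boundary.

No estimate on $\theta$ is needed near the boundary. Indeed, a walk close to the boundary leaves $I$ with high probability before it moves far or is discarded, so it is stopped nearby. The limit in (4.2) is bounded and continuous, and the claim follows. ∎

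### 4.2. Expansion in maps

Let $\xi_1,\dots,\xi_N$ be the eigenvalues of $\epsilon^{-4}(H-2)$, and let $Z(\tau)=\sum_ie^{\tau\xi_i}$.

By Wick's formula, the joint cumulant of $\operatorname{tr}H^{n_1},\dots,\operatorname{tr}H^{n_k}$ is a sum over connected oriented maps. Each map has $k$ numbered faces of degrees $n_i$, with a marked corner in each face. Its weight is the sum, over vertex labels in $I$, of $\prod_{\text{edges}}S$. We group the maps of genus $g$ by their excess
$$h=\#\text{edges}-\#\text{vertices}=2g+k-2.$$
The joint cumulant of $Z(\tau_1),\dots,Z(\tau_k)$ then becomes a sum $\sum_hC_{k,h}(\tau)$ of nonnegative functions on $(0,\infty)^k$.

**Lemma 4.4.** *Each measure $C_{k,h}(\tau)\,d\tau$ has a universal vague limit on $(0,\infty)^k$. For $t\ge1$,*
$$\int e^{-t\tau}\tau\,C_{1,-1}\,d\tau\le Ct^{-1/2},\qquad\int e^{-t(\tau_1+\tau_2)}C_{2,0}\,d\tau\le Ct^{-1}, \tag{4.4}$$
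$$\int e^{-t\sum_i\tau_i}\,C_{k,h}\prod_i\frac{d\tau_i}{\tau_i}\le(Ch)^h\,t^{(1-5h)/4}\qquad(h\ge1). \tag{4.5}$$
*The constant $C$ does not depend on $k$, $h$, $t$ or $d$.*

*Proof.* For the first claim it suffices to prove convergence of Laplace transforms, at arbitrary $t_1,\dots,t_k>0$. We write $\mathfrak m_i=\mathfrak m(t_i)$ and $E_i=2+\epsilon^4t_i$.

*Excess $-1$.* The maps are trees, and
$$\int e^{-t\tau}\tau\,C_{1,-1}\,d\tau=\epsilon^6\sum_x\dot u_x\to\int_0^\ell\dot{\mathsf u}_t. \tag{4.6}$$

*Excess $0$.* The maps are cycles with trees attached on both sides. The Laplace transform of $C_{2,0}$ is
$$\partial_{t_1}\partial_{t_2}\sum_{n\ge1}\frac1n\operatorname{tr}(\mathfrak m_1\mathfrak m_2S)^n=\operatorname{tr}(\dot{\mathfrak m}_1\dot{\mathfrak m}_2R)+\operatorname{tr}(\dot{\mathfrak m}_1\mathfrak m_2R\,\mathfrak m_1\dot{\mathfrak m}_2R).$$
The first term is $O(\epsilon^2)$. The second is a Riemann sum, with a universal limit by Lemmas 4.2 and 4.3. Both bounds in (4.4) follow from (4.1) and (4.3).

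*Excess $h\ge1$.* Integration against $\prod_ie^{-t_i\tau_i}d\tau_i/\tau_i$ gives the $i$-th face the weight $E_i^{-n_i}/n_i$, which removes the marked corners. Prune the trees from a map and suppress its vertices of degree two. What remains is a *scheme*, a map with all degrees at least three. If it has $v$ vertices and $e$ edges, then $3v\le2e$, $v\le2h$ and $e\le3h$.

The maps with a given scheme contribute
$$\frac1{|\mathrm{Aut}|}\sum_{\text{labels}}\ \prod_{\text{corners}}\mathfrak m\prod_{\text{edges}}R,$$
where each factor carries the parameters of the adjacent faces. This is $\epsilon^{4e-6v}$ times a bounded Riemann sum. By Lemmas 4.2 and 4.3 it has a universal limit, which is zero unless the scheme is cubic.

To prove (4.5), set all $t_i=t$, and put $\eta=\epsilon^4t$ and $\bar\theta=\bar{\mathfrak m}^2$. There are $2e$ corners, so we may give each edge the weight $\bar\theta\bar R$. On a spanning tree we use its row sum $\bar\theta/(1-\bar\theta)$. On the other $h+1$ edges we use (4.1). If $\eta\le1$, a scheme contributes at most
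$$N(C\eta^{-1/2})^{2h-1}(Cd^{-1}\eta^{-1/4})^{h+1}\le C^ht^{(1-5h)/4}.$$
If $\eta>1$, it contributes at most $NC^h(d^{-1}\eta^{-2})^{h+1}$, which obeys the same bound.

It remains to count the schemes. Let $c_g(e)$ be the number of rooted one-face maps of genus $g$ with $e$ edges. The Harer–Zagier recursion [HZ86] gives $c_g(e)\le4c_g(e-1)+4e^2c_{g-1}(e-2)$, and hence $c_g(e)\le5^ee^{2g}$.

Every map is obtained from a one-face map of the same genus by adding noncrossing chords in its face, and this can be done in at most $C^e$ ways. So there are at most $k!\,C^hh^{2g}$ schemes. Since $k+2g=h+2$, this is at most $(Ch)^h$. ∎

### 4.3. Proof of Theorem 4.1

Taking $t=h$ in (4.5) gives
$$\int_{(0,T]^k}C_{k,h}\prod_i\frac{d\tau_i}{\tau_i}\le(Ce^{kT})^h\,h^{(1-h)/4}, \tag{4.7}$$
which is summable in $h$. Hence the joint cumulants of $Z$, and therefore the functions $\mathbb E\prod_iZ(\tau_i)$, have universal vague limits. The latter functions are nonnegative and convex, so they converge locally uniformly on $(0,\infty)^k$.

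These functions are the Laplace transforms of the moment measures of the point process $\{\xi_i\}$. By the continuity theorem, the moment measures, weighted by the exponential of the sum of the coordinates, have universal weak limits. Let $\mathcal N(t)=\#\{i:\xi_i>t\}$. For $t$ outside a countable set, all the moments of $\mathcal N(t)$ therefore have universal limits.

We check that these moments determine a law. For an integer $n\ge1$, put
$$Y_n=\int_{1/(2n)}^{1/n}Z(\tau)\,\frac{d\tau}\tau.$$
By (4.4) with $t=n$ and (4.7) with $T=1/n$, the first $n$ cumulants of $Y_n$ lie in $[0,Cn^{3/2}]$. So $\mathbb EY_n^n$ is at most the $n$-th moment of a Poisson variable of mean $Cn^{3/2}$, which is at most $(Cn^{3/2}+n)^n$. Since $\mathcal N(t)\le C_tY_n$, we obtain
$$\mathbb E\,\mathcal N(t)^n\le(C_t\,n^{3/2})^n.$$
Carleman's condition for measures on $[0,\infty)$ is satisfied. Thus $\mathcal N(t)$ has a universal limit in law.

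By Theorem 3.8, $\mathbb P(\mathcal N(t)=0)\to F_\ell(t)$ for the chain, and hence also for the band matrix. Monotonicity and the continuity of $F_\ell$ extend this to every $t$.

It remains to show that no mass escapes to infinity. We have $1-F_\ell(t)\le e^{-t}\lim\mathbb EZ(1)$, so $F_\ell(t)\to1$ as $t\to+\infty$.

The limit in (4.6) is not identically zero, because $\mathsf u_t>\sqrt t$. So the limit law of $\mathcal N(t)$ has positive mean for some $t$, and $F_\ell$ is not constant. Finally, $\lambda_{\max}$ is a convex function of a Gaussian vector. Its distribution function is log-concave by Prékopa's theorem, and so is the limit $F_\ell$. A nonconstant, nondecreasing, log-concave function tends to $0$ at $-\infty$. ∎

## References

[AD15] R. Allez and L. Dumaz. Random matrices in non-confining potentials. *J. Stat. Phys.* 160 (2015).

[ABO23] J. Arista, E. Bisi and N. O'Connell. Matrix Whittaker processes. *Probab. Theory Related Fields* 187 (2023). arXiv:2203.14868.

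[Bou18] P. Bourgade. Random band matrices. *Proc. ICM 2018*. arXiv:1807.03031.

[CMS09] G. Chapuy, M. Marcus and G. Schaeffer. A bijection for rooted maps on orientable surfaces. *SIAM J. Discrete Math.* 23 (2009).

[Dys53] F. J. Dyson. The dynamics of a disordered linear chain. *Phys. Rev.* 92 (1953).

[FS10] O. N. Feldheim and S. Sodin. A universality result for the smallest eigenvalues of certain sample covariance matrices. *Geom. Funct. Anal.* 20 (2010).

[Fyo26] Y. V. Fyodorov. The $N$-channel white-noise Schrödinger operator in all three Dyson classes. I. arXiv:2611.21067.

[FLD26] Y. V. Fyodorov and P. Le Doussal. Exact spectral integrability of a finite-channel random Schrödinger operator: from fermionization of the Dyson–Riccati gas to Kontsevich integral. arXiv:2610.27154.

[HZ86] J. Harer and D. Zagier. The Euler characteristic of the moduli space of curves. *Invent. Math.* 85 (1986).

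[Ken80] J. T. Kent. Eigenvalue expansions for diffusion hitting times. *Z. Wahrsch. Verw. Gebiete* 52 (1980).

[LZ24] D.-Z. Liu and G. Zou. Edge statistics for random band matrices. arXiv:2401.00492.

[LZ26] D.-Z. Liu and G. Zou. Edge universality for inhomogeneous random matrices II: Markov chain comparison and critical statistics. arXiv:2604.20215.

[MP90] E. Marinari and G. Parisi. The supersymmetric one-dimensional string. *Phys. Lett. B* 240 (1990).

[Olv74] F. W. J. Olver. *Asymptotics and Special Functions*. Academic Press, 1974.

[Shi05] K. C. Shin. Eigenvalues of PT-symmetric oscillators with polynomial potentials. *J. Phys. A* 38 (2005).

[Sib75] Y. Sibuya. *Global Theory of a Second Order Linear Ordinary Differential Equation with a Polynomial Coefficient*. North-Holland, 1975.

[SP61] D. Slepian and H. O. Pollak. Prolate spheroidal wave functions, Fourier analysis and uncertainty I. *Bell System Tech. J.* 40 (1961).

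[Sod10] S. Sodin. The spectral edge of some random band matrices. *Ann. of Math.* 172 (2010).

[Sos99] A. Soshnikov. Universality at the edge of the spectrum in Wigner random matrices. *Comm. Math. Phys.* 207 (1999).

[Zet05] A. Zettl. *Sturm–Liouville Theory*. American Mathematical Society, 2005.
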